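\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\newcommand{\bz}{\mathbf z}

\title[Gowers uniformity in intervals of length $X^{11/20+\eps}$]{Quantitative Gowers uniformity of the primes and the M\"obius function in intervals of length $X^{11/20+\eps}$}
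\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Gowers norms on intervals of length $H\geq X^{11/20+\eps}$ in $[X,2X]$. For the von Mangoldt function minus its Siegel model, we obtain quasipolynomial savings outside $O(X^{1/30})$ exceptional intervals. There are no exceptions if $H\geq X^{5/9+\eps}$, or under the generalised Lindel\"of hypothesis. For the M\"obius function we save a power of the logarithm in every interval. The exponents in the literature are $5/8$ for quantitative bounds and $3/5$ for qualitative ones. The main new ingredient is a method for extracting small prime factors from a multilinear sum twisted by a nilsequence. It reduces every sum arising from Heath-Brown's identity to the Type II range.
\end{abstract}
\maketitle

\section{Statement of the results}

For $w\geq2$ put $P(w)=\prod_{p\leq w}p$ and
\[
\Lambda_w(n)=\frac{P(w)}{\varphi(P(w))}\1_{(n,P(w))=1},\qquad
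\widetilde\Lambda_w(n)=\Lambda_w(n)\bigl(1-\chi(n)n^{\beta-1}\bigr).
\]
Here $\beta\geq1-c_0/\log w$ is the possible Siegel zero of a real primitive character $\chi$ of conductor at most $w$, as in \cite{T}. If there is none, then $\widetilde\Lambda_w=\Lambda_w$. For an interval $I$ we write $\|f\|_{U^k(I)}=\|f\1_I\|_{U^k(\Z)}/\|\1_I\|_{U^k(\Z)}$.

Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT} proved qualitative Gowers uniformity on $(X,X+H]$ for $\Lambda$ when $H\geq X^{5/8+\eps}$, and for $\mu$ when $H\geq X^{3/5+\eps}$. Matom\"aki, Pandey, Pliego, Ter\"av\"ainen and Wang \cite{MPPTW} reached $3/5$ for $\Lambda$ as well. Ter\"av\"ainen \cite{T} proved the quantitative estimate \eqref{eq:main} below for $H\geq X^{5/8+\eps}$.

The exponent $3/5$ is a barrier for these arguments, however well the major arcs are understood. Below it, a convolution of five sequences of length $X^{1/5}$ is not of Type I, $I_2$ or II. In this paper we pass that barrier.

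\begin{theorem}[The primes]\label{thm:primes}
Let $k\geq2$ and $\eps>0$. There is $c=c(k,\eps)>0$ with the following property. If $X\geq3$ and $X^{11/20+\eps}\leq H\leq X$, then there is a union $\cE$ of $O_{k,\eps}(X^{1/30})$ intervals of length $H$ such that
\begin{equation}\label{eq:main}
\|\Lambda-\widetilde\Lambda_w\|_{U^k(x,x+H]}\ll_{k,\eps}w^{-2^{-k-2}}+\exp(-(\log X)^c)
\end{equation}
for all $x\in[X,2X]\setminus\cE$ and $2\leq w\leq\exp((\log X)^{1/10})$. One may take $\cE=\varnothing$ if $H\geq X^{5/9+\eps}$, or if the Lindel\"of hypothesis holds for Dirichlet $L$-functions.
\end{theorem}

At the shortest length, $[X,2X]$ contains about $X^{9/20}$ disjoint intervals.

\begin{theorem}[The M\"obius function]\label{thm:mobius}
Let $k\geq2$ and $\eps>0$. For all $X\geq3$ and $X^{11/20+\eps}\leq H\leq X$,
\[
\|\mu\|_{U^k(X,X+H]}\ll_{k,\eps}(\log X)^{-1/5}.
\]
\end{theorem}

Both results rest on an inverse theorem that holds in every interval.

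\begin{theorem}[Inverse theorem]\label{thm:inverse}
Let $k\geq2$ and $\eps>0$. There are $c,C>0$ such that the following holds for large $X$. Let $X^{11/20+\eps}\leq H\leq X^{14/25}$, $2\leq w\leq\exp((\log X)^{1/10})$ and $\log\log X\leq L\leq(\log X)^c$. If $\|\Lambda-\Lambda_w\|_{U^k(X,X+H]}\geq e^{-L}$, then there are an arithmetic progression $P\subset(X,X+H]$ and a real number $|t|\leq X^k$ with
\[
\Bigl|\sum_{n\in P}(\Lambda-\Lambda_w)(n)n^{it}\Bigr|\geq H\exp(-L^C).
\]
\end{theorem}

\subsection{Applications and extensions}
Theorem~\ref{thm:mobius} gives cancellation in $\sum_{X<n\leq X+H}\mu(n)\e(P(n))$ for every real polynomial $P$ of bounded degree when $H\geq X^{0.55+\eps}$. For linear $P$, Pliego and Wang \cite{PW} reached the exponent $0.58$. For $P=0$, the exponent $11/20$ is due to Matom\"aki and Ter\"av\"ainen \cite{MT}, and $19/35$ to \cite{MPPTW}.

We have not been able to remove $\cE$ unconditionally for $H<X^{5/9}$. By Theorem~\ref{thm:inverse}, what is missing is a twisted prime number theorem. The only case we cannot treat in all intervals is the mean square of a product of three Dirichlet polynomials of length near $X^{1/6}$; see Lemma~\ref{lem:meansquare}.

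Besides \cite{T}, we use two very recent preprints, each in one place. The estimate of Wang and Li \cite{WL} enters only in the assertion about $5/9$. The zero-free half-plane of \cite{OAI} enters only in Theorem~\ref{thm:mobius}, where it spares us a Siegel model for $\mu$.

\subsection{Outline of the proof}
Write $T=X/H$, so that the Type II range is $[T,H]$. The Type II inverse theorems of \cite{MSTT,T} reduce Theorem~\ref{thm:inverse} to the following claim: a nilsequence $F$ that correlates with a component of Heath-Brown's identity also correlates with some Type II sum. We prove this by moving small primes from one variable to another. Small prime factors were extracted in \cite{MR,MT} by Ramar\'e's identity, which fails on the primes. We insert instead the weight $\E_{q}\,q\1_{q\mid n}$, where $q$ runs over small primes. This weight is close to $1$ in Gowers norm along short progressions.

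\emph{Two long smooth variables.} In Section~\ref{sec:smooth} we cover the range of summation by short lines or parabolas. Along each of them $F$ is still a nilsequence, so the weight may be inserted. This develops the hyperbola decomposition of \cite{MSTT}.

\emph{Trilinear sums.} Section~\ref{sec:tri} treats $\sum\alpha(a)\beta(b)\gamma(c)F(abc)$ with arbitrary coefficients, which includes the five-fold convolution above. We pass to long walks in the graph joining $a$ to $b$, and slide these walks along lines. The endpoints of a long walk cannot determine its interior, so the weight may be inserted at some step. The resulting integers have many factorisations. Comparing two of them eliminates $F$, and a classical large values estimate then splits a factor off $b$.

Section~\ref{sec:major} contains the decomposition and the major arc estimates. Section~\ref{sec:final} completes the proofs.

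\section{Notation}

Fix $k\geq2$ and $0<\eps<1/1000$. We choose positive constants $\sigma,\kappa,c_1,c_2$ in this order, each sufficiently small in terms of $k$, $\eps$ and its predecessors. Implied constants may depend on all of these, except that exponents in $J^{O(1)}$ are absolute and those in $X^{O(\kappa)}$ do not depend on $\kappa$. The letter $c'$ denotes a positive constant that may vary. Until Section~\ref{sec:final} we assume that $X$ is large and that
\[
X^{11/20+\eps}\leq H\leq X^{14/25},\qquad T=X/H,\qquad T^+=TX^{3\kappa},\qquad J=\lfloor X^\sigma\rfloor.
\]
Thus $X^{11/25}\leq T\leq X^{9/20-\eps}$. We write $I=(x,x+H]$ with $x\in[X/2,4X]$, and $I'$ is any subinterval of $I$. The symbol $|\sum_{n\in I}\cdot\,|^*$ denotes the maximum over arithmetic progressions in $I$. We write $\e(t)=e^{2\pi it}$ and $[J]=\{1,\dots,J\}$.

A quantity is \emph{negligible} if it is $O(\exp(-c'(\log X)^{1/20}))$. A sequence is \emph{divisor-bounded} if it is $O((d(n)\log X)^{O(1)})$. We often use Shiu's bound \cite{Shiu}: the mean of $d(n)^{O(1)}$ on an interval of length at least $X^{c'}$ in $[1,X^2]$ is $\ll\log^{O(1)}X$. For $d$ and $d_3$ the means are $O(\log X)$ and $O(\log^2X)$.

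A \emph{factor of length $N$} is a bounded sequence supported on $n\asymp N$. It is \emph{smooth} if it equals $V(n/N)n^{i\tau}$, where $V^{(j)}\ll_j1$ and $\tau\ll X^\kappa$. An \emph{elementary convolution} is a convolution of $O(1)$ factors whose lengths have product $\asymp X$, in which every factor longer than $X^{1/10}$ is smooth. A \emph{Type II sum} is a convolution of two divisor-bounded sequences supported on $n\asymp A$ and $n\asymp X/A$, where $T^+\ll A\ll X/T^+$.

\emph{Large values.} Let $A(t)=\sum_{n\asymp N}a(n)n^{-1-it}$, with $a$ divisor-bounded and $N\leq X^{O(1)}$. Suppose that $|A(t)|\geq\delta$ at $R$ points that are $1$-separated and lie in an interval of length $U\leq X$. Put $\lambda=R\delta^2$. Then
\begin{align}
\lambda&\ll(1+U/N)\log^{O(1)}X,\label{eq:MV}\\
R&\ll(\delta^{-2}+UN^{-2}\delta^{-6})\log^{O(1)}X,\qquad \lambda\ll\bigl(1+(UR^2/N^2)^{1/3}\bigr)\log^{O(1)}X,\label{eq:Hux}\\
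\lambda^2&\ll X^{o(1)}\bigl(\lambda+R(N^{-2/5}+UN^{-8/5})\bigr),\label{eq:GM}\\
R\delta^6&\ll X^{o(1)}(\delta^2+U^{3/4}N^{-2}+UN^{-8/3})\qquad\text{if }N\leq U^{1/2}.\label{eq:WL}
\end{align}
These are the mean value theorem, Huxley's estimate \cite[Corollary 9.9]{IK} in two forms, the theorem of Guth and Maynard \cite[Theorem 1.1]{GM}, and \cite[Theorem 1]{WL}.

\emph{Lattice points.} Let $\cB\subset\R^n$, $n\leq4$, be a symmetric convex body of volume $V$, with polar body $\cB^*$. Apply Poisson summation to a majorant whose Fourier transform is supported in $\cB^*$. It shows that any translate of $O(1)\cB$ has a majorant $\Phi\geq0$ with
\begin{equation}\label{eq:poisson}
\sum_{\bn\in\Z^n}\Phi(\bn)\e(\theta\cdot\bn)\ll V\,|(\theta+\cB^*)\cap\Z^n|\qquad(\theta\in\R^n).
\end{equation}
We call $\cB$ \emph{round} if $J^3\cB^*\cap\Z^n=\{0\}$. In that case Mahler's transference theorem \cite[Chapter VIII]{Cassels} gives a basis of $\Z^n$ in $O(J^{-3})\cB$. Consequently:
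\begin{enumerate}[label=\textnormal{(R)}]
\item\label{round} The set $J^{-2}\cB$ contains $\asymp J^{-2n}V$ lattice points. A subgroup of index $g\leq\infty$ contains a proportion $O(1/g+1/J)$ of them, and it contains $O(V/g+V/J)$ points of any translate of $O(1)\cB$.
\end{enumerate}
Indeed, signed sums of at most $J$ basis vectors represent at least $\min(g,J)$ cosets of the subgroup. Translating by these sums enlarges either body by only a bounded factor.

\section{Quantitative nilsequence inputs}

We use the conventions of \cite[Section 3]{T}. A nilsequence has \emph{size at most $L$} if it is $1$-bounded, its dimension is at most $L$, and its complexity and Lipschitz norm are at most $e^L$. We say that $f$ \emph{$L$-correlates} with $F$ if $|\sum_{n\in I}f(n)F(n)|^*\geq e^{-L}H$. Always $L\geq\log\log X$.

\begin{lemma}[{Leng--Sah--Sawhney \cite[Theorem 1.2 and Lemma B.5]{LSS}}]\label{lem:LSS}
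Let $d\geq1$ be fixed, and let $f$ be $1$-bounded on an interval.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\|f\|_{U^{d+1}}\geq e^{-L}$, then $|\E fF|\geq\exp(-L^{O(1)})$ for some nilsequence $F$ of degree $d$ and size $L^{O(1)}$.
\item If $|\E fF|\geq\eta$ for a nilsequence $F$ of degree $d$ and size at most $L$, then $\|f\|_{U^{d+1}}\geq(\eta e^{-L})^{L^{O(1)}}$.
\end{enumerate}
\end{lemma}

The next lemma collects what we need from \cite{T}, which builds on Leng's equidistribution theorem \cite{Leng}.

\begin{lemma}[Descent from a Type II correlation]\label{lem:descent}
Let $L\leq(\log X)^{c_1}$. Suppose that a $1$-bounded function $f$ $L$-correlates with a nilsequence of degree less than $k$, step $s\geq1$ and size at most $L$. Then $f$ $L^{O(1)}$-correlates with a nilsequence $F$ of degree less than $k$ and size $L^{O(1)}$ for which one of the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
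\item The step of $F$ is less than $s$.
\item Suppose that some Type II sum $L'$-correlates with $F$, where $L\leq L'\leq(\log X)^{c_1}$. Then $f$ $(L')^{O(1)}$-correlates either with a nilsequence of degree less than $k$, step less than $s$ and size $(L')^{O(1)}$, or with $n^{it}$ for some $|t|\leq X^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Lemma 3.10]{T}, either (i) holds, or we may take $F$ to be a vertical nilcharacter of nonzero frequency on a group whose last nontrivial lower central subgroup is one-dimensional. Consider a Type II sum as in (ii). Since $T^+/T=X^{3\kappa}$, the length alternatives in the two results quoted next cannot occur.

If $s\geq2$, then \cite[Proposition 5.2]{T} factorises the polynomial sequence of $F$ through a subgroup of step less than $s$, with all parameters at most $\exp((L')^{O(1)})$. The last part of the proof of \cite[Proposition 7.1]{T} converts this into a correlation of $f$ with a nilsequence of lower step. That argument uses only that $f$ is bounded.

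If $s=1$, then $F$ is a multiple of a polynomial phase. By \cite[Theorem 4.2(iii)]{MSTT} there are $|t|\leq X^k$ and $q\leq\exp((L')^{O(1)})$ such that $F(n)n^{-it}$ has total variation at most $\exp((L')^{O(1)})$ on each residue class modulo $q$ in $I$. Partial summation finishes the proof.
\end{proof}

Put $d_0=\lceil(k+3)/\sigma\rceil$. We call a nilsequence \emph{tame} if it has degree at most $d_0$ and size at most $(\log X)^{c_1}$. For $Q\geq Q_0:=\exp((\log X)^{9/10})$, let $\cP_Q$ be the set of primes in $(Q,Q+Q/\log X]$, and define
\[
\varpi_Q(n)=\E_{q\in\cP_Q}\,q\1_{q\mid n}.
\]
By the prime number theorem, $\varpi_Q(n)\ll\log^3X$ for $1\leq n\leq X^{O(1)}$. We also fix $r=\lceil10/\eps\rceil$.

\begin{lemma}[Small prime factors along lines]\label{lem:pattern}
Let $\mathcal Q\subset[Q_0,\infty)$ be a set whose elements have product at most $X^{2r\kappa}$, any two differing by a factor of at least $2$. Let
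\[
g(j)=\bigl(\varpi_Q(\ell_0(j))-1\bigr)\prod_{i\geq1}\varpi_{Q_i}(\ell_i(j)),
\]
where $Q,Q_1,Q_2,\ldots\in\mathcal Q$, each element occurring at most four times. Here the $\ell_i\in\Z[j]$ have degree at most $1$ and map $[J]$ into $[1,X^2]$. Suppose that $\ell_0$ is nonconstant, that no prime of $\cP_Q$ divides both of its coefficients, and that it is not proportional to any $\ell_i$ with $i\geq1$ and $Q_i=Q$.

Then $\E_{j\in[J]}g(j)\Psi(j)$ is negligible whenever $\Psi$ is a product of at most $4r$ tame nilsequences, each composed with an integer polynomial of degree at most $4$.
\end{lemma}

\begin{proof}
Put $d=4d_0+1$. By Lemma~\ref{lem:LSS}(ii), it suffices to show that $\|g\|_{U^d[J]}\leq\exp(-(\log X)^{4/5})$. There are $O((\log X)^{1/10})$ factors, so any product of them is at most $Y=\exp((\log X)^{1/9})$. The quantity $\|g\|_{U^d[J]}^{2^d}$ is the average, over cubes $(j,\mathbf h)$ in $[J]$, of
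\[
\E_{q\in\cP_Q}(q\1_{q\mid\ell_0(j)}-1)G(j,\mathbf h),
\]
where $G\ll Y^{O(1)}$ is the product of all the other factors. A function of period and size $X^{O(\kappa)}$ has the same average over cubes as over a complete period, up to an error $X^{O(\kappa)}/J\leq1/Q$.

There are $O(\log X)$ primes $q$ that divide the leading coefficient of $\ell_0$, or the resultant of $\ell_0$ and some $\ell_i$ with $Q_i=Q$. The function $q\1_{q\mid\ell_0(j)}$ has mean at most $1$, so these primes contribute $O(Y^{O(1)}/Q)$.

For any other $q$, define $G_q$ by deleting the term of the prime $q$ from every copy of $\varpi_Q$ in $G$. Then $G_q$ is an average of functions whose periods are coprime to $q$. By the Chinese remainder theorem it contributes $O(1/Q)$. The difference $G-G_q$ is supported where $q$ divides one of $O(1)$ other forms $\ell_i(j+\omega\cdot\mathbf h)$. Each of these events has density at most $1/q$, and is either independent of the event $q\mid\ell_0(j)$ or disjoint from it. Hence $G-G_q$ contributes $O(Y^{O(1)}/Q)$.
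\end{proof}

\section{Sums with two smooth variables}\label{sec:smooth}

In this section $Q=X^\kappa$ and $\varpi=\varpi_Q$.

\begin{proposition}[Extracting a prime from a smooth variable]\label{prop:smooth}
Let $N_0N_1N_2\asymp X$, with $N_1\geq N_2$ and $N_0,N_2\ll T^+$. Let $\alpha$ be divisor-bounded and supported on $n\asymp N_0$. Let $\phi_1,\phi_2$ be smooth factors of lengths $N_1,N_2$, and let $F$ be tame. Then
\[
\frac1H\sum_{n_0n_1n_2\in I'}\alpha(n_0)\phi_1(n_1)\phi_2(n_2)(\varpi(n_1)-1)F(n_0n_1n_2)
\]
is negligible.
\end{proposition}

By Shiu's bound, the terms with $|\alpha|>Y$ contribute $O(Y^{-1}\log^{O(1)}X)$ for any $Y\geq1$. We may therefore assume that $|\alpha|\leq1$. Note that $N_1\geq T^{1/2}J^{10}$. The proof depends on whether
\begin{equation}\label{eq:linecond}
HN_1\max(1,N_2T^{-1/2})\geq N_0TX^\eps.
\end{equation}

\subsection{Decomposition into lines}
Assume \eqref{eq:linecond}. Let $\cI=\{i:N_i\geq T^{1/2}J^4\}$, so that $1\in\cI$, and put $m=|\cI|$. Fix the variables $n_i$ with $i\notin\cI$. Apply a smooth partition of unity at scale $T^{-1/2}$ to each $\log(n_i/n_1)$ with $i\in\cI\setminus\{1\}$. This gives $O(T^{(m-1)/2})$ cells. The terms in a cell lie in $\bz+O(1)\cB$, where $\bz\in\R^{\cI}$ is a point of the cell and
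\[
\cB=\Bigl\{\bv\in\R^{\cI}:|v_i|\leq z_iT^{-1/2},\ \Bigl|\sum_iv_i/z_i\Bigr|\leq1/T\Bigr\}.
\]
The volume $V$ of $\cB$ satisfies
\begin{equation}\label{eq:vol}
V\asymp T^{-1/2}\prod_{i\in\cI}N_iT^{-1/2}\gg J^{-8}T^{-1/2}\prod_{i=0}^2\max(1,N_iT^{-1/2})\gg J^{-8}X/T^2.
\end{equation}
Summed over all cells and all values of the fixed variables, these volumes total $O(H)$.

\emph{Cells that are not round.} A nonzero integer vector $\bk\in J^3\cB^*$ satisfies $k_iz_i\ll J^3T$ and $k_iz_i-k_1z_1\ll J^3T^{1/2}$. In particular no $k_i$ vanishes. There are $O(\prod_{i\in\cI}\xi/N_i)$ possible vectors with $|k_1z_1|\asymp\xi$, and each occurs for $O((J^3T/\xi)^{m-1})$ cells. So the number of pairs consisting of a cell and such a vector is $\ll J^{O(1)}T^{(m-1)/2}/V$. By \eqref{eq:poisson}, the cells that are not round contain $O(J^{O(1)}H/V)$ terms in all. We discard them.

\emph{Round cells.} In a round cell we replace $\bn$ by $\bn+j\bv$ and average over $j\in[J]$ and $\bv\in J^{-2}\cB\cap\Z^{\cI}$. We put $v_i=0$ for $i\notin\cI$. The shift changes $n_0n_1n_2$ by $O(H/J)$, and it changes the smooth weights by $O(1/J)$. By \ref{round}, we may also discard the pairs $(\bn,\bv)$ with $(n_1,v_1)>Q$. With an error $O(HX^{o(1)}/Q)$, the sum becomes
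\[
\sum_{\bn,\bv}\omega(\bn,\bv)\,\E_{j\in[J]}\alpha(n_0+jv_0)(\varpi(n_1+jv_1)-1)F\Bigl(\prod_i(n_i+jv_i)\Bigr),
\]
where $\omega\ll J^6/V$ and $\sum|\omega|\ll H\log^2X$.

Fix $(n_0,v_0)$ and apply Cauchy--Schwarz in $j$ to remove $\alpha$. By Lemma~\ref{lem:pattern}, two lines $(\bn,\bv)$ and $(\bn',\bv')$ have negligible inner product unless $v_1/n_1=v_1'/n_1'$. Given the first line, this equation leaves $O(Q)$ choices for $(n_1',v_1')$. There are then $O(1+N_2/T)$ choices for each of $n_2'$ and $v_2'$. The number of pairs $(n_0,v_0)$ is $O(N_0\max(1,N_0T^{-1/2}))$. By Cauchy--Schwarz over these pairs, the lines with equal slopes contribute
\[
\ll J^{O(1)}\bigl(HN_0\max(1,N_0T^{-1/2})/V\bigr)^{1/2}\ll J^{O(1)}HX^{-\eps/2},
\]
where we used \eqref{eq:vol} and \eqref{eq:linecond}. This proves the proposition in the present case.

\subsection{Decomposition into parabolas}
Now suppose that \eqref{eq:linecond} fails, and put $P=T/N_0$. Using each of the two terms in the maximum, we find that
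\begin{equation}\label{eq:parab}
N_0\geq X^{7/16},\qquad X^{-3\kappa}\ll P\leq X^{1/80},\qquad N_2\gg X^{1/5}P^2.
\end{equation}
Write $a$ for $n_0$ and apply Cauchy--Schwarz in $a$. It suffices to show that
\begin{equation}\label{eq:star}
\sum_{\substack{a,\ \bn=(n_1,\dots,n_4)\\an_1n_2,\ an_3n_4\in I'}}\phi(\bn)(\varpi(n_1)-1)(\varpi(n_3)-1)F(an_1n_2)\overline{F(an_3n_4)}
\end{equation}
is a negligible multiple of $H^2/N_0$, where $\phi(\bn)=\phi_1(n_1)\phi_2(n_2)\overline{\phi_1(n_3)\phi_2(n_4)}$. The number of terms is $O(H^2N_0^{-1}\log^2X)$, and each $\bn$ occurs $O(X^{3\kappa})$ times.

\emph{Cells.} The points $\bn$ lie close to the cone $n_1n_2=n_3n_4$. Parametrise this cone as $\rho\bz$, where $\rho\asymp1$, $z_1z_2=z_3z_4=N_1N_2$, $z_1/z_2=e^u$ and $z_3/z_4=e^{u'}$. The parameters $u,u'$ range over intervals of bounded length. Take a bump function $\psi\geq0$ of integral $1$, and attach to the cell $(u,u',\rho)$ the weight
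\[
\psi\Bigl(T^{1/2}\bigl(\log\tfrac{n_1}{n_2}-u\bigr)\Bigr)\psi\Bigl(T^{1/2}\bigl(\log\tfrac{n_3}{n_4}-u'\bigr)\Bigr)\psi\Bigl(T^{1/3}\bigl(\sqrt{\tfrac{n_1n_2}{N_1N_2}}-\rho\bigr)\Bigr).
\]
These weights integrate to $1$ against $T^{4/3}\,du\,du'\,d\rho$. For $\bv\in\R^4$ put $s_i=v_i/z_i$ and $\ell(\bv)=s_1+s_2$. Define $\cB=\cB(u,u')$ by
\[
|\ell(\bv)|\leq T^{-1/3},\qquad|s_1-s_2|,\ |s_3-s_4|\leq T^{-1/2},\qquad|s_1+s_2-s_3-s_4|\leq1/T.
\]
Its volume is $V\asymp(N_1N_2)^2T^{-7/3}$, so that $T^{4/3}V\asymp PH^2/N_0$. We have
\begin{equation}\label{eq:cone}
4n_1n_2=N_1N_2\bigl(\ell(\bn)^2-(n_1/z_1-n_2/z_2)^2\bigr),
\end{equation}
and similarly for $n_3n_4$. Hence the terms of \eqref{eq:star} in a cell have $\bn\in\rho\bz+O(1)\cB$.

\emph{Dual vectors.} For $\bk\in\Z^4$ write $\xi_i=k_iz_i$ and $t(\bk)=\sum_i\xi_i$. Up to constants, $\cB^*$ is given by
\[
|t(\bk)|\leq T^{1/3},\qquad|\xi_1-\xi_2|,\ |\xi_3-\xi_4|\leq T^{1/2},\qquad|\xi_i|\leq T.
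\]
Put $\Theta=J^4T^{1/2}$ and
\[
\Sigma=\Sigma(u,u')=\sum_{\bk}\min(1,T^{1/3}/|t(\bk)|),
\]
where the sum is over $\bk\neq0$ with $|\xi_1-\xi_2|,|\xi_3-\xi_4|\leq\Theta$ and $|\xi_i|\leq J^4T$. We claim that
\begin{equation}\label{eq:Sigma}
\iint\Sigma\,du\,du'\ll J^{O(1)}\Bigl(\frac{T^{5/6}}{N_2^2}+\frac T{N_1N_2}+\frac1V\Bigr)\ll J^{O(1)}P^{-5}X^{-1/80}.
\end{equation}
The second inequality follows from \eqref{eq:parab}: after multiplication by $P^5$, the three terms are $O(PX^{-1/40})$, $O(P^4T^2/X)$ and $O(P^3T^{13/3}/X^2)$. For the first inequality there are three cases.

If $k_1=k_3=0$, then $k_2,k_4\ll\Theta/N_2$. The condition $|t(\bk)|\leq\tau$ holds on a set of measure $O(\tau/(N_2|\bk|))$. Summing over $\bk$ and over dyadic $\tau$ gives $O(T^{1/3}\Theta N_2^{-2}\log X)$.

Suppose that $k_1\neq0=k_3$; the reverse case is symmetric. Then $|t(\bk)|\asymp|\xi_1|$, since $N_1\geq J^6\Theta$. There are $O(\xi^2/(N_1N_2))$ pairs $(k_1,k_2)$ with $|\xi_1|\asymp\xi$, and each occurs on a set of measure $O(\Theta/\xi)$. There are $O(1+\Theta/N_2)$ choices for $k_4$. The total is again $O(T^{1/3}\Theta N_2^{-2}\log X)$.

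Finally, let $|\xi_1|\asymp\xi$ and $|\xi_3|\asymp\xi'$ be nonzero, with $\xi\geq\xi'$ say. Each $\bk$ occurs on a set of measure $O(\Theta^2/(\xi\xi'))$. We have
\[
|\xi_1+\xi_2|=2\sqrt{k_1k_2N_1N_2}+O(\Theta^2/\xi),
\]
and similarly for $\xi_3+\xi_4$. So for each of the $O(\xi'^2/(N_1N_2))$ pairs $(k_3,k_4)$, the condition $|t(\bk)|\leq\tau$ confines $k_1k_2$ to an interval of length $O((\tau+\Theta^2/\xi')\xi/(N_1N_2))$. By the divisor bound, the mean number of such $\bk$ is
\[
\ll X^{o(1)}\Bigl(\frac{\Theta^2}{N_1N_2}+\frac{\tau\xi'\Theta^2}{(N_1N_2)^2}\Bigr).
\]
Summing dyadically gives \eqref{eq:Sigma}.

If $\cB$ is not round, then $\Sigma\geq J^{-4}$, and by \eqref{eq:poisson} the cell contains $O(J^4V\Sigma)$ points $\bn$. By \eqref{eq:Sigma} we may discard these cells.

\emph{Directions.} For round $\cB$, let $\cY$ be the set of $\bv\in J^{-2}\cB\cap\Z^4$ such that no prime of $\cP_Q$ divides $v_1$. By \ref{round}, $|\cY|\gg J^{-8}V$. Let $T^{-2/3}\leq\eta\leq1$, and apply \eqref{eq:poisson} to the part of $\cB$ on which $|\ell|\leq\eta T^{-1/3}$. For any interval $K$ of length $O(\eta T^{-1/3})$, this gives
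\begin{equation}\label{eq:conc}
\mathbb P_{\bv\in\cY}(\ell(\bv)\in K)\ll J^{O(1)}(\eta+\Sigma).
\end{equation}

Put $h(y)=4x/(N_1N_2y^2)$ and $b=h''(2\rho)/2\asymp N_0$, and define
\[
\gamma_{\bv}=b\,\ell(\bv)^2,\qquad\lambda_{\bv}(\bn)=\bigl(h'(2\rho)+2b(\ell(\bn)-2\rho)\bigr)\ell(\bv).
\]
Let $\bn\in\rho\bz+O(1)\cB$, $\bv\in\cY$ and $j\in[J]$. By \eqref{eq:cone} and Taylor's theorem,
\begin{equation}\label{eq:taylor}
\frac x{(n_1+jv_1)(n_2+jv_2)}=\frac x{n_1n_2}+j\lambda_{\bv}(\bn)+j^2\gamma_{\bv}+O\Bigl(\frac1{PJ}\Bigr).
\end{equation}
We want both coefficients to be close to integers. Let $\nu_0,\nu_1\geq0$ be smooth bump functions of mean $1$ on $\R/\Z$, centred at $0$, of widths $1/(PJ^4)$ and $1/(PJ^2)$. Set
\[
\mathcal N(\bn)=\E_{\bv\in\cY}\,\nu_0(\gamma_{\bv})\nu_1(\lambda_{\bv}(\bn)).
\]
We show that $\mathcal N$ is close to $1$ on average over $\rho$, or equivalently over $b$. The set $\cY$ does not depend on $\rho$. The Fourier series of $\nu_0$ and $\nu_1$ may be truncated at $PJ^5$.

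Expand $\nu_0$ and average over $b$. This bounds $\E_b|\E_{\bv}\nu_0(\gamma_{\bv})-1|^2$ by the sum, over $0<|m|,|m'|\leq PJ^5$, of the probability that $|m\ell(\bv)^2-m'\ell(\bv')^2|\leq1/N_0$. That condition confines $\ell(\bv')$ to two intervals of length $O(N_0^{-1/2})$. By \eqref{eq:conc}, the sum is $\ll J^{O(1)}P^2(T^{1/3}N_0^{-1/2}+\Sigma)$.

Next, by \eqref{eq:poisson} and the bound $\nu_0\ll PJ^4$,
\[
\frac1V\sum_{\bn\in\rho\bz+O(1)\cB}\bigl|\E_{\bv}\nu_0(\gamma_{\bv})(\nu_1(\lambda_{\bv}(\bn))-1)\bigr|^2
\ll J^8P^2\sum_{m,m'}\E_{\bv,\bv'}\bigl|\bigl(2b\,\ell(m\bv-m'\bv')\,\ell+\cB^*\bigr)\cap\Z^4\bigr|.
\]
Every nonzero vector $\bk$ counted on the right occurs in $\Sigma$, and satisfies $t(\bk)=4b\,\ell(m\bv-m'\bv')+O(T^{1/3})$. This holds for a proportion $O(\min(1,T^{1/3}/|t(\bk)|))$ of the values of $b$. The vector $\bk=0$ is counted only if $\ell(\bv')$ lies in a certain interval of length $O(T^{1/3}/N_0)$. So the mean over $b$ is $\ll J^{O(1)}P^4(T^{2/3}/N_0+\Sigma)$.

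Combining these estimates with \eqref{eq:parab} and \eqref{eq:Sigma}, the integral of $V^{-1}\sum_{\bn}|\mathcal N(\bn)-1|^2$ over round cells is $O(P^{-1}X^{-1/100})$. By Cauchy--Schwarz,
\begin{equation}\label{eq:L1}
T^{4/3}\iiint\sum_{(a,\bn)}|\mathcal N(\bn)-1|\,du\,du'\,d\rho\ll X^{-1/300}H^2/N_0,
\end{equation}
where the sum is over the terms of \eqref{eq:star} in the cell. The same bound holds when $I$, the cells and the bump functions are enlarged by bounded factors.

\emph{Sliding along parabolas.} By \eqref{eq:L1}, we may insert $\mathcal N(\bn)$ into \eqref{eq:star}. Fix a cell, $\bv$ and $j\in[J]$. Apply the bijection
\[
(a,\bn)\longmapsto\bigl(a+j\lfloor\lambda_{\bv}(\bn)\rceil+j^2\lfloor\gamma_{\bv}\rceil,\ \bn+j\bv\bigr)
\]
of $\Z^5$, where $\lfloor\cdot\rceil$ is the nearest integer. On the support of the weights, \eqref{eq:taylor} and \eqref{eq:cone} show that $an_1n_2$ and $an_3n_4$ change by $O(H/J)$. Since $\lambda_{\bv}(\bn+j\bv)=\lambda_{\bv}(\bn)+2j\gamma_{\bv}$, each smooth weight changes by $O(1/J)$ times an enlarged weight. By \eqref{eq:L1} and the divisor bound, we may keep the weights and cutoffs at their original values, with an error $O(X^{o(1)}H^2/(N_0J))$.

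We now average over $j$. Both arguments of $F$ are polynomials of degree at most $4$ in $j$. By Lemma~\ref{lem:pattern}, the average is negligible unless $v_1/n_1=v_3/n_3$. In that case $(n_1,n_3)\gg T^{1/3}$. Since $n_1n_2-n_3n_4\ll H/N_0=o(T^{1/3})$, this forces $n_1n_2=n_3n_4$. There are only $HX^{o(1)}$ such terms, and \eqref{eq:L1} disposes of them. This completes the proof of Proposition~\ref{prop:smooth}.\qed

\section{A trilinear inverse theorem}\label{sec:tri}

Throughout this section,
\begin{equation}\label{eq:tri}
A,B\ll T^+,\qquad C\ll X^{1/5},\qquad ABC\asymp X.
\end{equation}
In particular $A,B\geq X^{7/20}$ and $C>X^{1/10}$. The sequences $\alpha,\beta,\gamma$ are $1$-bounded factors of lengths $A,B,C$, and $F$ is tame.

\begin{proposition}[From trilinear sums to Type II sums]\label{prop:tri}
Let $L\leq(\log X)^{c_1}$, and suppose that
\begin{equation}\label{eq:trihyp}
\Bigl|\sum_{abc\in I'}\alpha(a)\beta(b)\gamma(c)F(abc)\Bigr|\geq e^{-L}H.
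\end{equation}
Then some Type II sum $L^{O(1)}$-correlates with $F$.
\end{proposition}

We need three lemmas. The first is a variant of an estimate of Heath-Brown and Iwaniec \cite{HBI}.

\begin{lemma}[Three Dirichlet polynomials]\label{lem:three}
Put $U=X^{9/20-\eps/2}$. Let $\mathsf A,\mathsf B,\mathsf C$ be Dirichlet polynomials as in \eqref{eq:MV}, of lengths $A',B'\leq U$ and $C\ll X^{1/5}$, with $A'B'C\geq X^{1-3\kappa}$. If $\cT$ is a measurable subset of an interval of length $U$, then
\[
\int_{\cT}|\mathsf A\mathsf B\mathsf C|\,dt\ll\log^{O(1)}X\,\sup_{\cT}|\mathsf C|+X^{-c'}.
\]
\end{lemma}

\begin{proof}
We suppress powers of $\log X$ and assume that $B'\leq A'$. Values below $1/X$ may be ignored. Consider $R$ separated points at which the three polynomials have dyadic sizes $\delta_A,\delta_B,\delta$. Their contribution is $\delta(\lambda_A\lambda_B)^{1/2}$, where $\lambda_A=R\delta_A^2$ and $\lambda_B=R\delta_B^2$. By \eqref{eq:MV} this is $O(X^{-c'})$ unless
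\[
\delta^{-2}\leq CX^{-1/10-\eps/2},
\]
which we now assume. Applying \eqref{eq:Hux} to $\mathsf C^2$ gives $R\ll\delta^{-4}+UC^{-4}\delta^{-12}$. It follows that
\[
R\delta^3\ll X^{1/10},\qquad CR^2\delta^3\ll X^{9/20}+C^{7/2}X^{-3/20-5\eps}\ll X^{11/20-5\eps}.
\]
By \eqref{eq:Hux} again,
\[
\delta^2\lambda_A\lambda_B\ll\delta^2+\Bigl(\frac{UR^2\delta^6}{B'^2}\Bigr)^{1/3}+\Bigl(\frac{UR^2\delta^3}{A'B'}\Bigr)^{2/3}.
\]
Since $B'\gg X^{7/20-3\kappa}$ and $A'B'\geq X^{1-3\kappa}/C$, the last two terms are $O(X^{-c'})$.
\end{proof}

\subsection{Sampling by a random slope}
Put $T'=TJ^3$ and $s_0=T^{-1/2}J^{-3}$, and let $s$ be uniformly distributed in $[s_0,2s_0]$. For a bump function $\psi\geq0$ of integral $1$, define
\[
\nu_s(n)=\frac{T'}n\sum_{u\in\Z}\psi\bigl(T'(s-u/n)\bigr)=\sum_{m\in\Z}\widehat\psi(mn/T')\e(mns).
\]
If $n\ll T^+$, only the integer $u(n)$ nearest to $ns$ contributes to the first sum. For $n\asymp A$ or $n\asymp B$ we have $\E_s\nu_s(n)=1+O(X^{-1/10})$.

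\begin{lemma}[Sampling]\label{lem:sample}
Let $g(a,b,c)$ be $1$-bounded and supported on $a\asymp A$, $b\asymp B$, $c\asymp C$ with $abc=x+O(H)$. Then
\[
\E_s\sum_a\nu_s(a)\Bigl|\sum_{b,c}g(a,b,c)(\nu_s(b)-1)\Bigr|\ll H/J.
\]
The same holds with $a$ and $b$ interchanged.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz and the bound $\nu_s(a)\ll T'/A$. Truncate the Fourier series at $M=JT'/B$ and integrate over $s$. The left side is then $O(1+(T'\mathcal N)^{1/2})$, where $\mathcal N$ counts the tuples with
\[
abc,\ ab'c'=x+O(H),\qquad0<|m|,|m'|\leq M,\qquad|mb-m'b'|\leq1/s_0.
\]
For such a tuple, the integer $\Delta=mc'-m'c$ is $O(J^4T^{1/2}C/B)$. This is $O(H/A)$, because $B^2\geq J^4T^{3/2}$.

If $\Delta=0$, choose $(a,b',c')$ and $m$, and use the divisor bound for $(m',c)$. There are then $O(X^{3\kappa})$ choices for $b$. This gives $O(J^{O(1)}HT/B)$ tuples.

If $\Delta\neq0$, the divisor bound gives $O(J^{O(1)}C^2T^{3/2}/B^2)$ choices for $(c,c',m,m')$. We have $bc-b'c'\ll H/A$ and $(c,c')\leq|\Delta|\ll H/A$. So there are $O(HB/(AC))=O(B^2/T)$ pairs $(b,b')$, and then $O(X^{3\kappa})$ values of $a$. Altogether,
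\[
\frac{T'\mathcal N}{H^2}\ll J^{O(1)}\Bigl(\frac{T^2}{HB}+\frac{C^2T^{3/2}}{H^2}\Bigr)\ll J^{O(1)}X^{-\eps}.\qedhere
\]
\end{proof}

\subsection{Long walks}
Give finitely supported functions on the positive integers the inner product $\langle f,g\rangle=\sum_nf(n)\overline{g(n)}/n$. Define
\[
\cM g(a)=\frac aH\sum_{b,c:\ abc\in I'}\gamma(c)F(abc)g(b).
\]
The adjoint $\cM^*$ is obtained by conjugating $\gamma$ and $F$. Both operators interchange the scales $A$ and $B$.

Let $m\leq(\log X)^{1/40}$ be a positive integer. For $1\leq i\leq r$ put
\[
W_i=\prod_{l=1}^m\varpi_{Q_{i,l}},\qquad Q_{i,l}=2^{(i-1)m+l}X^{\kappa/m}.
\]
Thus $W_i(n)=\E_e\,e\1_{e\mid n}$, where $e=X^{\kappa+o(1)}$ is a random product of $m$ primes. Applying Shiu's bound for each $e$, we obtain
\begin{equation}\label{eq:Mbound}
\|\cM g\|_\infty+\|\cM(W_ig)\|_\infty\ll\|g\|_\infty\log X
\end{equation}
for $g$ supported at scale $A$ or $B$. The same holds for $\cM^*$.

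\begin{lemma}[A long walk meets the weights]\label{lem:walk}
The quantity
\[
\mathcal S=\Bigl\langle\prod_{i=1}^r\bigl(\cM\cM^*-\cM W_i\cM^*W_i\bigr)\overline\alpha,\ \overline\alpha\Bigr\rangle
\]
is negligible.
\end{lemma}

\begin{proof}
\emph{Lifting one step to lines.} Given $s$ and $0\leq j\leq J$, put $a^{(j)}=a+ju(a)$ for vertices on the $A$ side and $b^{(j)}=b-ju(b)$ for vertices on the $B$ side. We claim that, for $1$-bounded $g$,
\begin{equation}\label{eq:lift}
\E_s\sum_a\frac{\nu_s(a)}a\Bigl|\cM g(a^{(j)})-\frac aH\sum_{b,c:\ abc\in I'}\nu_s(b)\gamma(c)F(a^{(j)}b^{(j)}c)g(b^{(j)})\Bigr|\ll\frac1J.
\end{equation}
For $j=0$ this is Lemma~\ref{lem:sample}. For general $j$, substitute $(a^{(j)},b^{(j)})$ for $(a,b)$ in the case $j=0$. Let $\tilde\nu_s$ be defined with a wider bump function. On its support $u(n^{(j)})=u(n)$, so the substitution is injective there, and its image contains the support of $\nu_s$. Since $Js_0^2T'=J^{-2}$, we have
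\[
\nu_s(n^{(j)})=\nu_s(n)+O(J^{-2}\tilde\nu_s(n)),\qquad a^{(j)}b^{(j)}c=abc+O(H/J^2).
\]
By Lemma~\ref{lem:sample}, the mean of $\sum\tilde\nu_s(a)\tilde\nu_s(b)$ over any set of $K$ triples is $O(K+H/J)$. We apply this to all triples, and to those within $O(H/J^2)$ of an endpoint of $I'$. This proves \eqref{eq:lift}. The analogous statement holds for $\cM^*$.

\emph{Regular vertices.} Call $a$ \emph{regular} for $s$ if
\[
(a,u(a))\leq Q_0\qquad\text{and}\qquad\frac aH\sum_{b,\ c\asymp C:\ abc\in I'}\nu_s(b)\leq\log^2X,
\]
and define regularity of $b$ in the same way. Give $(s,a)$ the mass $\nu_s(a)/a$. Each pair $(a,u)$ then has mass $O(1/(A^2s_0))$, so the first condition fails on a set of mass $O(1/Q_0)$. By Lemma~\ref{lem:sample} and Shiu's bound, the second fails on a set of mass $O(1/J)$. By Lemma~\ref{lem:sample} again, the edges with an irregular endpoint have total mass $O(Q_0^{-1}\log X)$, an edge having mass $\nu_s(a)\nu_s(b)/H$.

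Let $\nu'_s$ be the restriction of $\nu_s$ to regular vertices. Then \eqref{eq:lift} holds for $\nu'_s$ with the bound $O(Q_0^{-1}\log X)$. The lifted operators now have norm at most $\log^2X$ on $L^1(\nu'_s(n)/n)$. Also $\|W_i\|_\infty\leq\exp((\log X)^{1/30})$. We apply \eqref{eq:lift} $2r$ times in succession and average over $j$. Up to a negligible error,
\[
\mathcal S=\E_s\sum_\pi\omega_s(\pi)\Gamma(\pi)\,\E_{j\in[J]}\alpha(a_0^{(j)})\overline{\alpha(a_r^{(j)})}\,\Psi_\pi(j)\prod_{i=1}^r\bigl(1-W_i(b_i^{(j)})W_i(a_i^{(j)})\bigr).
\]
Here $\pi=(a_0,b_1,a_1,\dots,b_r,a_r)$ runs over walks. Each step determines its value of $c$, because $AB$ is much larger than $H$. The weight $\omega_s(\pi)$ is $\nu'_s(a_0)/a_0$ times the product of $n\nu'_s(n')/H$ over the steps $n\to n'$. Its total mass is $O(\log^{4r}X)$. The number $\Gamma(\pi)$ is a product of values of $\gamma$ and $\overline\gamma$. The function $\Psi_\pi$ is a product of $2r$ copies of $F$ or $\overline F$ composed with quadratic polynomials.

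\emph{Orthogonality of walks.} Fix $s,a_0,a_r$ and apply Cauchy--Schwarz in $j$ to remove $\alpha$. Call $n,n'$ \emph{parallel} if $u(n)/n=u(n')/n'$. Consider two walks $\pi,\pi'$.

Suppose that for some $i\geq1$ neither $a_i,a_i'$ nor $b_i,b_i'$ are parallel. Then the four linear polynomials in $j$ at position $i$ are pairwise nonproportional, since those on the $A$ side increase and those on the $B$ side decrease. By regularity, Lemma~\ref{lem:pattern} applies. It lets us replace the $2m$ factors of $W_i(b_i^{(j)})W_i(a_i^{(j)})$ by $1$, one at a time. Hence the inner product of the two walks is negligible.

Otherwise, for every $i\geq1$, one of $a_i',b_i'$ is parallel to its counterpart in $\pi$. A regular vertex is parallel to $O(Q_0)$ vertices of the same scale. A single step has weight
\[
\ll\frac{T'}H\max\Bigl(\frac AB,\frac BA\Bigr)\ll J^4T^4C/X^2\ll X^{-3\eps}.
\]
So for given $\pi$, these walks $\pi'$ have total weight at most $X^{-\eps r}\leq X^{-10}$. There are fewer than $X$ pairs $(a_0,a_r)$, so their contribution is negligible as well.
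\end{proof}

\subsection{Comparing two factorisations}
\begin{proof}[Proof of Proposition~\ref{prop:tri}]
We show that \eqref{eq:trihyp} implies an inequality of the same form at the lengths $(AE,B/E,C)$, where $X^{\kappa/4}\leq E\leq X^{2\kappa}$, with $L^{O(1)}$ in place of $L$. After $O(1)$ repetitions the first length enters $[T^+,T^+X^{2\kappa}]$, which proves the proposition.

\emph{Inserting the weights.} Take $m=\lceil KL\rceil$, where $K$ is a large constant. Until $K$ is chosen, implied constants do not depend on it. Since $\cM\cM^*$ is positive semidefinite, \eqref{eq:trihyp} and Jensen's inequality give
\[
\langle(\cM\cM^*)^r\overline\alpha,\overline\alpha\rangle\geq e^{-O(L)}.
\]
By Lemma~\ref{lem:walk}, some other term in the expansion of $\mathcal S$ has size at least $e^{-O(L)}$. Let $W=W_i$ be the first weight in that term. By \eqref{eq:Mbound}, there is a $1$-bounded factor $\alpha_1$ of length $A$ such that $\cD=\cM(W\alpha_1)$ satisfies
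\[
\sum_bW(b)|\cD(b)|/b\geq e^{-O(L)},\qquad\|\cD\|_\infty\ll\log X.
\]
By Cauchy--Schwarz, $\sum_bW(b)|\cD(b)|^2/b\geq e^{-O(L)}$. We expand one copy of $\cD$ and both weights to get
\[
\E_{e,e'}\frac{ee'}H\sum_{ee'abc\in I'}\alpha_1(e'a)\overline{\cD(eb)}\gamma(c)F(ee'abc)\geq e^{-O(L)}.
\]

\emph{Eliminating $F$.} For $S\subset[m]$, define $e_S,e'_S$ by exchanging the $l$th primes of $e$ and $e'$ for all $l\in S$. This preserves both the distribution of $(e,e')$ and the product $ee'$. We may therefore replace $\alpha_1(e'a)\overline{\cD(eb)}$ by its average $\E_S\,\alpha_1(e'_Sa)\overline{\cD(e_Sb)}$. Now apply Cauchy--Schwarz to remove $\gamma F$. With a suitable bump function $\psi\geq0$, we obtain
\[
\E_{S,S'}\E_{e,e'}\sum_{a,b,\ c\asymp C}\frac{T\psi(T\log(ee'abc/x))}{abc}\,\alpha_1(e'_Sa)\overline{\alpha_1(e'_{S'}a)}\,\overline{\cD(e_Sb)}\cD(e_{S'}b)\geq e^{-O(L)}.
\]
By Hoeffding's inequality and Shiu's bound, the pairs with $|S\triangle S'|<m/4$ contribute $O(e^{-m/8}\log^4X)$. We choose $K$ so large that they may be dropped, and fix a remaining pair for which the inner expression is at least $e^{-O(L)}$ in modulus. Then
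\[
e_S=gf,\qquad e_{S'}=gf',\qquad e'_S=g'f',\qquad e'_{S'}=g'f,
\]
where $f,f',g,g'$ are independent random products of primes, and $f,f'\asymp E$ for some $E\in[X^{\kappa/4},X^{2\kappa}]$. By Fourier inversion,
\[
\Bigl|\E\int\widehat\psi\Bigl(\frac{-t}{2\pi T}\Bigr)\Bigl(\frac{ff'gg'}x\Bigr)^{-it}\mathsf A(t)\mathsf B(t)\mathsf C(t)\,dt\Bigr|\geq e^{-O(L)},
\]
where
\[
\mathsf A(t)=\sum_a\frac{\alpha_1(g'f'a)\overline{\alpha_1(g'fa)}}{a^{1+it}},\quad
\mathsf B(t)=\sum_b\frac{\overline{\cD(gfb)}\cD(gf'b)}{b^{1+it}},\quad
\mathsf C(t)=\sum_{c\asymp C}\frac1{c^{1+it}}.
\]

\emph{Splitting off a factor.} The integral may be truncated at $TX^\kappa$. Van der Corput's estimates give $\mathsf C(t)\ll(1+|t|)^{-1}+X^{-c'}$ in this range. So by Lemma~\ref{lem:three} we may restrict further to $|t|\leq e^{O(L)}$.

We fix $t$, $f'$ and $g'$ by the pigeonhole principle. Since $\mathsf A(t)$ does not involve $g$, it is now a bounded function of $f$ alone. Put $b_1=gb$, and use $\E_g\,g\1_{g\mid b_1}\leq(\log X)^{4m}\leq\exp(L^{O(1)})$. We obtain $1$-bounded sequences $\lambda$ and $\beta_1$ with
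\[
\Bigl|\E_f\lambda(f)\sum_{b_1\asymp B/E}\frac{\beta_1(b_1)\cD(fb_1)}{b_1}\Bigr|\geq\exp(-L^{O(1)}).
\]
By the definition of $\cD$, the left side equals
\[
\frac1H\Bigl|\sum_{a_1b_1c\in I'}\alpha_2(a_1)\beta_1(b_1)\gamma(c)F(a_1b_1c)\Bigr|,\qquad\alpha_2(a_1)=\E_f\,f\1_{f\mid a_1}\lambda(f)(W\alpha_1)(a_1/f).
\]
The sequence $\alpha_2$ is supported on $a_1\asymp AE$ and is at most $\exp(L^{O(1)})$ in modulus. This is the required inequality.
\end{proof}

\section{Decomposition and major arcs}\label{sec:major}

\subsection{Arithmetic decomposition}
Put $Z=\exp((\log X)^{1/30})$. A factor $a$ is \emph{oscillating} if $\sum_na(n)\chi(n)n^{-1-it}$ is negligible for all characters $\chi$ of modulus at most $Z^2$ and all $X^{1/10}\leq|t|\leq X^{k+1}$. By the Vinogradov--Korobov estimates, the following are oscillating:
\begin{itemize}
\item smooth factors, and restrictions of $\mu$ to intervals, of length at least $X^\kappa$ (see \cite[Lemma 6.5]{T});
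\item restrictions of smooth factors to the primes in an interval, of length $N\geq\exp((\log X)^{3/4})$.
\end{itemize}
An elementary convolution is \emph{reduced} if some product of its lengths lies in $[T^+,X/T^+]$, or if it can be grouped as in \eqref{eq:tri} with $\gamma$ a single smooth factor.

\begin{lemma}[Reduction]\label{lem:reduce}
For every elementary convolution $f$ there is an integral $f'$ of reduced elementary convolutions, of total mass $O(\log^{O(1)}X)$, such that $H^{-1}\sum_{n\in I'}(f-f')(n)F(n)$ is negligible for all $I'$ and all tame $F$. Either $f'=f$, or every convolution in $f'$ has an oscillating factor of length $X^\kappa$.
\end{lemma}

\begin{proof}
Let $N_1\geq N_2\geq\cdots$ be the lengths, padded with trivial factors of length $1$. Suppose that no product of them lies in $[T^+,X/T^+]$.

If $N_1N_2<T^+$, then also $N_3N_4<T^+$, and so $N_1N_2N_5N_6\cdots>X/T^+$. Multiply $N_1N_2$ by $N_5,N_6,\dots$ in turn. At some $N_j\ll X^{1/5}$ the product jumps from below $T^+$ to above $X/T^+$. This gives \eqref{eq:tri} with $C=N_j>X^{1/10}$, so $f$ is reduced.

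Otherwise Proposition~\ref{prop:smooth} applies. If $N_1>X/T^+$, we use it with $\phi_2=\1_{\{1\}}$. If $N_1<T^+$ and $N_1N_2>X/T^+$, we use it with the two longest factors, which are both longer than $X^{1/10}$. In either case we may replace $\phi_1$ by $\phi_1\varpi_Q$, where $Q=X^\kappa$. Write $n_1=qn$ and separate $q$ from $n$ in $\phi_1(qn)$ by Mellin inversion, truncated at height $X^\kappa$. This expresses $\phi_1\varpi_Q$ as an integral, of mass $O(\log^2X)$, of convolutions of an oscillating factor of length $Q$ with a smooth factor of length $N_1/Q$. The error is $O(X^{-10})$. Each such step creates a new factor of length $X^\kappa$, so the process stops after $O(1)$ steps.
\end{proof}

Call $f$ \emph{$L$-admissible} if $f\ll\log^{O(1)}X$ and $f=\sum_\nu c_\nu\chi_\nu f_\nu+f_0$ on $[X/2,5X]$, where the following conditions hold. The number of terms and the coefficients $c_\nu$ are $O(\log^{O(1)}X)$. The $\chi_\nu$ are Dirichlet characters of modulus at most $e^L$. The mean of $|f_0|$ on every interval of length $H$ is negligible. Each $f_\nu$ is an elementary convolution which
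\begin{enumerate}[label=\textnormal{(\alph*)}]
\item has a factor longer than $X^{4/5}$, or
\item has an oscillating factor of length at most $X^\kappa$, or
\item has at most $22$ factors, those of length at least $X^\kappa$ being oscillating.
\end{enumerate}

\begin{proposition}[Correlation with a Type II sum]\label{prop:toII}
Let $L\leq(\log X)^{c_2}$. If an $L$-admissible function $L$-correlates with a nilsequence $F$ of degree less than $k$ and size at most $L$, then some Type II sum $L^{O(1)}$-correlates with $F$.
\end{proposition}

\begin{proof}
The progression giving the correlation has modulus at most $e^{O(L)}$. Expand its congruence condition and the $\chi_\nu$ into additive characters. Then some $f_\nu$ has correlation at least $e^{-O(L)}H$ on an interval $I'$ with $F(n)\e(an/q)$, where $q\leq e^{O(L)}$. By Lemma~\ref{lem:reduce}, the same holds for a reduced convolution. If this is not already a Type II sum, we truncate its coefficients at $e^{O(L)}$ using Shiu's bound, and apply Proposition~\ref{prop:tri}. Finally we remove $\e(an/q)$ by passing to a residue class.
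\end{proof}

\subsection{Mean squares}
From now on $U=TX^{2\kappa}$. Fix a character $\chi$ of modulus at most $Z^2$. To a factor $a_i$ we attach the polynomial $\mathsf A_i(t)=\sum_na_i(n)\chi(n)n^{-1-it}$. For $|t_0|\leq X^k$ put
\[
\cT(t_0)=\{t:|t-t_0|\leq U,\ |t|\geq X^{1/10}\}.
\]

\begin{lemma}[Mean squares at high frequency]\label{lem:meansquare}
Let $a_1,\dots,a_m$, with $m\leq22$, be oscillating factors of lengths $N_1\geq\dots\geq N_m\geq X^\kappa$, those longer than $X^{1/10}$ being smooth. Suppose that $X^{1/2-23\kappa}\leq\prod_iN_i\leq X$, and put $\mathsf A=\prod_i\mathsf A_i$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The integral $\int_{\cT(t_0)}|\mathsf A|^2$ is negligible unless $m=3$ and $N_3>U^{1/3}$.
\item In the remaining case, the part of the integral with $|\mathsf A_3|^2\geq X^\kappa U(N_1N_2)^{-8/5}$ is negligible.
\item The whole integral is negligible if $H\geq X^{5/9+\eps}$, or under the Lindel\"of hypothesis for Dirichlet $L$-functions.
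\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\prod_iN_i\geq U^{10/9}X^\eps$.

\emph{One or two factors.} If $m=1$, let $a_2$ be trivial and $N_2=1$. The factor $a_1$ is smooth. Let $\varpi=\varpi_Q$ with $Q=X^\kappa$. As in Lemma~\ref{lem:reduce}, $a_1\varpi$ has an oscillating factor of length $Q$. Bounding that factor pointwise and using \eqref{eq:MV}, we see that $a_1\varpi$ makes a negligible contribution.

To treat $a_1(\varpi-1)$, majorise the range of integration by a function with compactly supported Fourier transform $\psi$. We must then bound
\[
\frac U{(N_1N_2)^2}\sum_{b,b'\asymp N_2}\Bigl|\sum_{n,n'}\phi(n)\overline{\phi(n')}(\varpi(n)-1)(\varpi(n')-1)\chi(n)\overline{\chi(n')}\Bigl(\frac n{n'}\Bigr)^{-it_0}\psi\Bigl(U\log\frac{nb}{n'b'}\Bigr)\Bigr|,
\]
where $\phi$ is a smooth factor of length $N_1$. The points $(n,n')$ lie in $O(1)\cB$, where
\[
\cB=\{(v,v'):|v|\leq N_1,\ |vb-v'b'|\leq N_1N_2/U\}
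\]
has volume $\asymp N_1^2/U$. A nonzero integer point $(k_1,k_2)\in J^3\cB^*$ has $0<|k_i|\ll J^3U/N_1$ and $k_1b'+k_2b\ll J^3N_2/N_1$. By the divisor bound there are $O(J^{O(1)}UN_2/N_1)$ such quadruples $(b,b',k_1,k_2)$. By \eqref{eq:poisson}, the bodies that are not round contribute $O(J^{O(1)}U/(N_1N_2))$.

If $\cB$ is round, use \ref{round} to choose a lattice point $(v,v')\in J^{-2}\cB$ such that no prime of $\cP_Q$ divides $v$. Shift $(n,n')$ by $j(v,v')$ and average over $j\in[J]$. The smooth weights change by $O(X^\kappa/J)$. By \ref{round} we may discard the points proportional to $(v,v')$. Up to an error $O(1/X)$, the factor $((n+jv)/(n'+jv'))^{-it_0}$ is a polynomial phase of degree $d_0$ in $j$. The characters may be expanded into linear phases at a cost of $Z^4$. Lemma~\ref{lem:pattern} now gives a negligible bound.

\emph{At least three factors.} Put $N=N_m$ and $M=N_1\cdots N_{m-1}\geq X^{1/3-O(\kappa)}$. Consider $R$ separated points of $\cT(t_0)$ at which $|\mathsf A_m|\asymp\delta$ and $|\mathsf A_1\cdots\mathsf A_{m-1}|\asymp\delta_M$. Their contribution is $\lambda\delta^2$, where $\lambda=R\delta_M^2$. Write $D=\delta^{-2}$. Applying \eqref{eq:MV} to $\mathsf A_m^j$ gives
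\begin{equation}\label{eq:powers}
R\ll(1+UN^{-j})D^j\log^{O(1)}X.
\end{equation}
If $\delta\geq X^{-\kappa^2}$, the choice $j=\lceil1/\kappa\rceil$ gives $R\ll X^{3\kappa}$. Then $\lambda\ll\log^{O(1)}X$ by \eqref{eq:Hux}, which suffices because $\delta$ is negligible.

We may therefore assume that $\delta<X^{-\kappa^2}$ and $\lambda\delta^2\geq X^{-\kappa^2}$. Then \eqref{eq:MV} and \eqref{eq:GM} give $M<U$ and
\begin{equation}\label{eq:crit}
D\leq X^{2\kappa^2}U/M,\qquad R/D^2\geq X^{-3\kappa^2}\min(M^{2/5},M^{8/5}/U).
\end{equation}
Write $N=U^\nu$. Since $M\geq U^{10/9-\nu}X^\eps$, we have $1\leq D\leq U^{\nu-1/9}$.

Use \eqref{eq:powers} with $j=6$, $5$, $4$ for $\nu$ in $[\frac19,\frac16]$, $[\frac16,\frac29]$, $[\frac29,\frac5{18}]$ respectively. In each case $R/D^2\ll U^{1/3+o(1)}$. This contradicts \eqref{eq:crit}, as $M\geq U^{5/6}X^\eps$. For $\nu\in[\frac5{18},\frac13]$, the choice $j=3$ gives $R/D^2\ll U^{8/9-2\nu+o(1)}$. This also contradicts \eqref{eq:crit}, because
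\[
\tfrac89-2\nu\leq\min\bigl(\tfrac49-\tfrac25\nu,\ \tfrac79-\tfrac85\nu\bigr).
\]
Hence $N>U^{1/3}$, and $M<U$ forces $m=3$. This proves (i).

Now $R\ll D^3X^{o(1)}$, so $D\geq X^{-4\kappa^2}\min(M^{2/5},M^{8/5}/U)$. The first inequality in \eqref{eq:crit} then rules out $M>U^{5/6}$. Therefore $\delta^2\leq X^{4\kappa^2}UM^{-8/5}\leq X^{-1/12}$, which proves (ii).

Under the Lindel\"of hypothesis, the smooth factor $a_3$ has $D\geq\min(N,X^{1/5})X^{-o(1)}$. This contradicts \eqref{eq:crit}.

Finally let $H\geq X^{5/9+\eps}$, and suppose that $|\mathsf A_i|\asymp\delta_i$ at our points. By \eqref{eq:MV}, $R\delta_i^6\leq X^{o(1)}$ for each $i$. Hence
\[
\lambda\delta^2\leq X^{o(1)}\min_i(R\delta_i^6)^{1/3}.
\]
Since $N_1\geq X^{1/6-O(\kappa)}$, the estimate \eqref{eq:WL}, with $\max(U,N_1^2)$ in place of $U$, gives $R\delta_1^6\ll X^{o(1)}\delta_1^2+X^{-\eps/2}$. This suffices if $\delta_1\leq X^{-\kappa}$. Otherwise $R\leq X^{7\kappa}$, and $R\delta_3^6\leq X^{-1/5}$.
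\end{proof}

\subsection{Twisted sums}
\begin{proposition}[Major arcs]\label{prop:major}
Let $f$ be $L$-admissible with $e^L\leq Z$. There is a union $\cE$ of $O(X^{1/30})$ intervals of length $H$ with the following property. Let $\chi$ have modulus at most $Z$. Suppose that $X^{-9/10}\sum_{n\in K}f(n)\chi(n)$ is negligible for all intervals $K\subset[X/2,4X]$ of length at most $X^{9/10}$. Then
\[
\sum_{n\in I'}f(n)\chi(n)n^{-it_0}\ll H/Z
\]
for all $x\in[X,3X]\setminus\cE$ and $|t_0|\leq X^k$. One may take $\cE=\varnothing$ if every $f_\nu$ is of kind \textnormal{(a)} or \textnormal{(b)}, or under either hypothesis of Lemma~\ref{lem:meansquare}\textnormal{(iii)}.
\end{proposition}

\begin{proof}
On $I$, the function $\chi\chi_\nu(n)n^{-it_0}$ is a combination of $Z^{O(1)}$ tame polynomial phases, up to an error $O(1/X)$. So we may replace each $f_\nu$ by the function $f_\nu'$ of Lemma~\ref{lem:reduce}. Let $f'$ be the resulting function, and put $\mathsf F(t)=\sum_nf'(n)\chi(n)n^{-1-it}$. Let $T_1=TX^\kappa$, let $\psi$ be a bump function of integral $1$, and write $\Psi(u)=\int\psi(v)e^{iuv}\,dv$. Up to $O(HX^{-\kappa/2})$, the sum of $f'\chi n^{-it_0}$ over $I'$ is the integral over $y\in I'$ of
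\begin{equation}\label{eq:perron}
T_1\sum_n\frac{f'(n)\chi(n)}{n^{1+it_0}}\psi\Bigl(T_1\log\frac ny\Bigr)=\frac1{2\pi}\int\mathsf F(t)y^{i(t-t_0)}\Psi\Bigl(\frac{t-t_0}{T_1}\Bigr)dt.
\end{equation}
We split the integral smoothly at $|t|\asymp X^{1/10}$.

\emph{Low frequencies.} Here we may replace the last factor by $\Psi(-t_0/T_1)$. What remains is a smooth average of $f'\chi$ at scale $X^{9/10}$ around $y$. By Lemma~\ref{lem:reduce} we may change $f'$ back to $f$. The average is then negligible by hypothesis.

\emph{High frequencies.} We may restrict to $\cT(t_0)$, and we treat each reduced convolution separately. Those of the form \eqref{eq:tri} are negligible by Lemma~\ref{lem:three}. Suppose that a convolution is a Type II sum with an oscillating factor of length at most $X^\kappa$. We bound that factor pointwise. Both remaining sides have length $\gg U$, so Cauchy--Schwarz and \eqref{eq:MV} give a negligible bound.

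A convolution of kind (a) is never reduced. So we are left with the Type II sums $f_\nu=f_\nu'$ of kind (c). The polynomial of such a sum is $\mathsf A\mathsf B$, where $\mathsf A$ is the product of the factors of length at least $X^\kappa$ on the longer side, and $\int_{\cT(t_0)}|\mathsf B|^2\ll\log^{O(1)}X$. Lemma~\ref{lem:meansquare} now proves the last assertion of the proposition. In general it reduces us to $\mathsf A=\mathsf A_1\mathsf A_2\mathsf A_3$ and to those $t$ with
\[
|\mathsf A_3(t)|^2\leq\delta_0^2:=X^\kappa UM^{-8/5}\leq X^{-1/12},\qquad M=N_1N_2\geq X^{1/3-O(\kappa)}.
\]
Call $(y,t_0)$ \emph{bad} if these $t$ contribute at least $\eta=Z^{-2}$ to \eqref{eq:perron}. Put $U'=UX^\kappa$. At the cost of halving $\eta$, we may round $t_0$ to a multiple of $T$ and $y$ to a multiple of $X/U'$.

\emph{There are few bad $t_0$.} If $(y,t_0)$ is bad, then $\int_{|t-t_0|\leq U}|\mathsf A|^2\geq\eta^3$. Suppose that this holds at $t_1,\dots,t_K$, spaced at least $U'$ apart. Let $a$ be the coefficient sequence of $\mathsf A$ and $Y$ its length. Let $\langle\cdot,\cdot\rangle_v$ be the normalised inner product on $(v,ve^{1/U}]$. Gallagher's lemma gives
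\[
\E_{v\asymp Y}|\langle a,n^{it_i}\rangle_v|^2\gg\eta^3
\]
for each $i$. By the Bombieri--Hal\'asz inequality and Shiu's bound,
\[
K\eta^3\ll\log^{O(1)}X\Bigl(1+\sum_{i\neq j}\E_{v\asymp Y}|\langle n^{it_i},n^{it_j}\rangle_v|\Bigr).
\]
The mean square of the last inner product is bounded by an average, over $h\ll Y/U$, of normalised sums of $(1+h/n)^{i(t_i-t_j)}$ over $n\asymp Y$. For $|h|\geq X^{-\kappa/2}Y/U$ the phase has size between $X^{\kappa/2}$ and $X^{k+1}$. Van der Corput's estimates therefore give the bound $O(X^{-c'})$. Thus $K\eta^3\ll(1+K^2X^{-c'})\log^{O(1)}X$. This also applies to any subset of the $t_i$, so $K\leq X^{o(1)}$. Hence only $X^{O(\kappa)}$ rounded values of $t_0$ occur.

\emph{There are few bad $y$.} Fix $t_0$, and let $y_l=m_lX/U'$, $1\leq l\leq E$, be bad. We sum over $l$ with suitable unimodular coefficients $\zeta_l$ and apply Cauchy--Schwarz. This gives
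\[
E^2\leq X^{o(1)}\delta_0^2\int_{|t-t_0|\leq U}|\mathsf A_1\mathsf A_2(t)|^2\Bigl|\sum_l\zeta_lm_l^{it}\Bigr|^2dt.
\]
The $m_l$ are distinct integers of size $O(U')$. Heath-Brown's sparse mean value theorem \cite[Theorem 4]{HB18} bounds the integral by
\[
X^{o(1)}\bigl(E^2+EU'/M+E^{7/4}U'^{3/4}/M\bigr).
\]
Since $M\geq U'^{2/3}$, the third term is dominated by the other two. As $\delta_0^2\leq X^{-1/12}$, we conclude that
\[
E\leq X^{o(1)}\delta_0^2U'/M\leq X^{O(\kappa)}T^2X^{-13/15}\leq X^{1/30-\eps}.
\]
There are $X^{O(\kappa)}$ choices of $t_0$, $\nu$ and $\chi$. We let $\cE$ consist of the points within $2H$ of some bad $y$.
\end{proof}

\section{Step descent and proofs of the main results}\label{sec:final}

\begin{proposition}[Step descent]\label{prop:descent}
There are $c,C>0$ such that the following holds. Let $X^{11/20+\eps}\leq H\leq X^{14/25}$ and $\log\log X\leq L\leq(\log X)^c$. If $f$ is $L$-admissible and $\|f\|_{U^k(I)}\geq e^{-L}$, then $f$ $L^C$-correlates with $n^{it}$ for some $|t|\leq X^k$.
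\end{proposition}

\begin{proof}
Divide $f$ by a power of $\log X$ to make it $1$-bounded. By Lemma~\ref{lem:LSS}(i), it $L^{O(1)}$-correlates with a nilsequence of degree less than $k$ and size $L^{O(1)}$. If the step is zero, we take $t=0$. Otherwise we apply Lemma~\ref{lem:descent}. In case (ii) of that lemma, Proposition~\ref{prop:toII} supplies the Type II sum. So we either reach the conclusion or lower the step, with $L$ replaced by $L^{O(1)}$. The step can be lowered at most $k-1$ times.
\end{proof}

We decrease $c$ so that $cC\leq1/40$. The progression in the conclusion then has modulus at most $\exp(2L^C)\leq Z^{1/10}$.

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Apply Heath-Brown's identity \cite{HB82} of order $11$, with a smooth dyadic partition of the variables that do not carry $\mu$. This writes $\Lambda$ as a combination of elementary convolutions of kind (c).

By the fundamental lemma of the sieve, $\Lambda_w=a*1+f_0$. Here $a\ll\log X$ is supported on $[1,X^{1/10}]$, and the mean of $|f_0|$ on intervals of length $H$ is negligible; compare \cite[Lemma 6.1]{T}. The function $a*1$ splits into convolutions of kind (a). Thus $\Lambda-\Lambda_w$ is admissible, and Proposition~\ref{prop:descent} applies.
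\end{proof}

For the other two theorems we may assume that $H\leq X^{14/25}$. Indeed, a longer interval splits into intervals of length $X^{0.558}$, for which there is no exceptional set. The Gowers--Cauchy--Schwarz inequality then transfers the bound, as at the end of \cite[Section 7]{T}.

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Put $z=\exp((\log X)^{1/11})$. By \cite[Lemma 6.4]{T},
\[
\|\widetilde\Lambda_z-\widetilde\Lambda_w\|_{U^k(I)}\ll\min(w,z)^{-2^{-k-2}}+\exp(-c'(\log X)^{4/5}),
\]
so it suffices to treat $w=z$. Let $L_1=(\log X)^c$, and let $q_\beta$ be the exceptional conductor at level $z$, if it exists.

If it does not exist, or if $q_\beta\leq e^{L_1}$, take $f=\Lambda-\widetilde\Lambda_z$ and $L=L_1$. This function is $L$-admissible by the previous proof, since the weight $n^{\beta-1}$ can be distributed over the factors.

Otherwise take $f=\Lambda-\Lambda_z$ and $L=L_1^{1/(2C)}$. By \cite[Lemma 6.3]{T},
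\[
\|\widetilde\Lambda_z-\Lambda_z\|_{U^k(I)}\ll q_\beta^{-2^{-k-2}}+\exp(-c'(\log X)^{4/5}),
\]
which is acceptable.

Let $\cE$ be the set given by Proposition~\ref{prop:major}. Suppose that $x\notin\cE$ and $\|f\|_{U^k(I)}\geq e^{-L}$. Proposition~\ref{prop:descent} gives $|t|\leq X^k$ and a progression $P\subset I$, of modulus $q\leq\exp(2L^C)$, with
\[
\Bigl|\sum_{n\in P}f(n)n^{it}\Bigr|\geq H\exp(-L^C).
\]
The residue class of $P$ must be coprime to $q$, since otherwise only powers of one prime contribute. In the second case above we also have $q<q_\beta$. So in both cases \cite[Proposition 6.8]{T} applies. It bounds the sum of $f$ over any progression of modulus $q$ in an interval of length $X^{9/10}$ by $O(X^{9/10}\exp(-c'(\log X)^{1/10}))$. Hence Proposition~\ref{prop:major} applies to every character modulo $q$, and the sum over $P$ is $O(H/Z)$. This is a contradiction.
\end{proof}

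\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
Let $P_1=\exp((\log X)^{3/4})$ and $P_2=\exp((\log X)^{19/20})$. Let $g$ be the indicator function of the integers whose prime factors all lie in $(P_1,P_2]$. Then $\mu*g$ is the restriction of $\mu$ to the integers with no prime factor in that range. An upper bound sieve, applied to the $2^k$ forms of a cube, gives
\[
\|\mu*g\|_{U^k(I)}\ll\log P_1/\log P_2=(\log X)^{-1/5}.
\]
It remains to show that $f=\mu-\mu*g$ satisfies $\|f\|_{U^k(I)}<1/\log X$.

We have $f(n)=-\sum_{m\mid n,\,m>1}g(m)\mu(n/m)$. For squarefree $m>1$, Ramar\'e's identity gives
\[
g(m)=\sum_{pm'=m}\frac{g(p)g(m')}{\Omega(m')+1},
\]
where $\Omega$ counts prime factors with multiplicity. The $m$ that are not squarefree contribute a negligible error in mean, since they are divisible by $p^2$ for some $P_1<p\leq P_2$. So do the terms with $m'>X^\kappa$: we bound them by inserting $(m'/X^\kappa)^{1/\log P_2}$ and applying Shiu's theorem. Now apply Heath-Brown's identity to $\mu$. This shows that $f$ is admissible with all components of kind (b), the oscillating factor being the sum over $p$.

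By \cite{OAI}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. Hence $\sum_{n\leq y}\mu(n)\chi(n)\ll X^{7/8+\kappa}$ for $y\leq4X$ and all $\chi$ of modulus at most $Z$. Since $pm'\leq X^{2\kappa}$, the hypothesis of Proposition~\ref{prop:major} holds for all these characters. That proposition therefore applies with $\cE=\varnothing$. It applies equally with $X/d$ and $H/d$ in place of $X$ and $H$, for any $d\leq Z$.

Suppose that $\|f\|_{U^k(I)}\geq1/\log X$, and take $L=\log\log X$. Proposition~\ref{prop:descent} gives a progression $I'\cap(a+q\Z)$, with $q\leq Z^{1/10}$, on which the sum of $f(n)n^{it}$ is at least $H\exp(-L^C)$ in modulus. Put $d=(a,q)$. Since $d<P_1$, we have $f(dn)=\mu(d)f(n)\1_{(n,d)=1}$. We write the elements of the progression as $dn$ and expand the condition on $n$ into Dirichlet characters. Proposition~\ref{prop:major} then bounds the sum by $O(H/Z^{1/2})$, a contradiction.
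\end{proof}

\end{document}
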